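\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{{\bf u}}
\newcommand{\bE}{{\bf E}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\e}{\epsilon}

\begin{document}
\title{Boundedness and Anomalous Decay for the 2D Fully Parabolic Keller-Segel System with Critical Cellular Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the fully parabolic Keller-Segel system in $\R^2$ with relaxation time $\tau>0$, no chemical degradation and critical mass $8\pi$. When $\tau=0$, solutions with finite second moment are known to aggregate in infinite time. We prove that this never happens when $\tau>0$. Without any symmetry assumption, the cell density is bounded and its maximum decays like $t^{-\min\{2\tau,1\}+o(1)}$. For $\tau>1/2$ the rate is exactly $1/t$. For $\tau\le1/2$ the density approaches a steady state of the parabolic-elliptic system whose width grows like $t^{\tau+o(1)}$.
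\end{abstract}

\section{Introduction}
This paper is concerned with the long-time behavior of the two-dimensional fully parabolic Keller-Segel system \cite{KS}:
\begin{align}\label{KS}
\left\{\begin{array}{ll}
\partial_tn=\Delta n-\nabla\cdot(n\nabla c),&x\in\R^2,\ t>0,\\
\tau\partial_tc=\Delta c+n,&x\in\R^2,\ t>0,\\
(n,c)(\cdot,0)=(n_0,c_0),&x\in\R^2.
\end{array}\right.
\end{align}
Here $n$ is the density of a population of cells, and $c$ is the concentration of an attracting chemical which they secrete. The constant $\tau>0$ is the relaxation time of the chemical. The cellular mass $M=\int n\,dx$ is conserved, and both $M$ and the equations are invariant under the scaling
\begin{equation}\label{scaling}
(n,c)\mapsto\big(\rho^2n(\rho x,\rho^2t),\,c(\rho x,\rho^2t)\big),\qquad\rho>0.
\end{equation}

Setting $\tau=0$ gives the parabolic-elliptic Patlak-Keller-Segel (PKS) system. Its solutions with finite second moment spread self-similarly if $M<8\pi$ and blow up in finite time if $M>8\pi$ \cite{BDP}. At the critical mass $M=8\pi$ it has the steady states
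\begin{equation}\label{bubble}
Q_{\e,a}(x)=\frac{8\e^2}{(\e^2+|x-a|^2)^2},\qquad\e>0,\ a\in\R^2,
\end{equation}
which we call bubbles. Blanchet, Carrillo and Masmoudi \cite{BCM} proved that critical solutions with finite second moment collapse to a Dirac mass in infinite time. Solutions which concentrate a bubble of width $(\ln t)^{-1/2}$ were constructed in \cite{GhM,DDDMW}, and the long-time dynamics at this mass were recently determined by Buseghin and Collot \cite{BC}.

Much less is known when $\tau>0$, because the second moment no longer satisfies a closed equation and there is no comparison principle. Global existence for $M<8\pi$ was proved in \cite{CC,Mi}. For $M=8\pi$ it was obtained by Mizoguchi \cite{Mi} under a symmetry or moment condition, and by Hosono \cite{Ho1} without one. These results give no bound that is uniform in time. Such a bound was found recently in \cite{Ho2} for radial solutions with $M<8\pi$, when the chemical is degraded. Self-similar asymptotics below the critical mass were studied in \cite{CEM,CM} under further conditions on $\tau$ or on the solution. Biler, Corrias and Dolbeault \cite{BCD} showed that self-similar solutions of \eqref{KS} have mass less than $8\pi$ if $\tau\le1/2$, and may have larger mass if $\tau$ is large. To our knowledge, it has remained unknown, even for radial data, whether the infinite-time aggregation of \cite{BCM} occurs in \eqref{KS}.

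Our aim is to show that it does not occur for any $\tau>0$, and to determine the decay exponent. The exponent can be guessed as follows. A point mass $8\pi$ placed at the origin at time zero produces the field
\[
\nabla c=-\frac{4x}{|x|^2}e^{-\tau|x|^2/4t}\approx-\frac{4x}{|x|^2}+\frac{\tau x}{t}\qquad\text{for }|x|\ll\sqrt t.
\]
The Newtonian part balances diffusion, and the correction dilates lengths like $t^\tau$. This is slower than diffusive spreading precisely when $\tau<1/2$.

Our method has a parallel in the work of Kong, Lai and Tawri \cite{KLT} on the stochastic version of the self-consistent Keller-Segel-Navier-Stokes system of Gong and He \cite{GH}. They use the free energy
\begin{equation}\label{free}
\int_{\R^2}\Big(n\ln n-\frac12n(-\Delta)^{-1}n+\frac12|\bu|^2\Big)dx,
\end{equation}
in which the work exchanged between the cells and the fluid velocity $\bu$ cancels. They modify it so that it is bounded below on the whole plane, and they treat the external force as an error. We view \eqref{KS} as a PKS system coupled in the same way to an irrotational ``fluid'', namely the lag of $\nabla c$ behind the Newtonian field. A related splitting of the chemical energy appears in \cite{CC}. The modification we need differs from the truncation in \cite{KLT}: we subtract from $\bu$ the lag produced by a point mass, which then acts as the external force. At $M=8\pi$ the resulting functional is scale invariant and, up to a constant, nonnegative.

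It remains to show that $\bu$ does not disturb the dilation $t^\tau$. For this we prove a \L ojasiewicz-type inequality for the logarithmic Hardy-Littlewood-Sobolev (HLS) deficit. We then compare two rates. The memory of the past in the modified free energy fades almost like $t^{-2}$, whereas the mass which avoids the aggregate decays more slowly than $t^{-\gamma}$ for some $\gamma<2$.

\subsection{Definitions and Main Results}
We assume throughout that
\begin{equation}\label{data}
0\le n_0\in L^1\cap L^\infty(\R^2),\qquad|x|^2n_0\in L^1(\R^2),\qquad c_0\in L^1\cap H^1\cap W^{1,\infty}(\R^2).
\end{equation}

\begin{definition}
A \textbf{mild solution} of \eqref{KS} on $[0,T)$ is a pair $n\in L^\infty_{loc}([0,T);L^1\cap L^\infty)$, $c\in L^\infty_{loc}([0,T);L^1\cap W^{1,\infty})$ such that
\begin{align}
n(t)&=e^{t\Delta}n_0-\int_0^t\nabla\cdot e^{(t-t')\Delta}(n\nabla c)(t')\,dt',\label{mildn}\\
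c(t)&=e^{t\Delta/\tau}c_0+\frac1\tau\int_0^te^{(t-t')\Delta/\tau}n(t')\,dt'.\label{mildc}
\end{align}
\end{definition}

The standard fixed-point argument gives a unique maximal mild solution on an interval $[0,T_*)$, and $\|n(t)\|_{L^\infty}$ is unbounded if $T_*<\infty$. For $t>0$, both $n$ and $c$ are smooth in time with values in every $W^{k,p}(\R^2)$. Moreover $n>0$ if $M>0$, and the second moment and Fisher information of $n$ are locally bounded. These facts justify the differentiations below. Our main result is the following.

\begin{theorem}\label{main}
Let $\tau>0$, and assume \eqref{data} and $\int_{\R^2}n_0\,dx=8\pi$. Then the mild solution of \eqref{KS} is global, $n$ is bounded on $\R^2\times(0,\infty)$, and
\begin{equation}\label{rate}
\lim_{t\to\infty}\frac{\ln\|n(t)\|_{L^\infty}}{\ln t}=-\min\{2\tau,1\}.
\end{equation}
More precisely:
\begin{itemize}
\item[(i)] If $\tau>1/2$, there is $C>0$ such that $C^{-1}\le t\|n(t)\|_{L^\infty}\le C$ for all $t\ge1$.
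\item[(ii)] If $\tau\le1/2$, then $t\|n(t)\|_{L^\infty}\to\infty$, and there are $x(t)\in\R^2$ and $\lambda(t)=t^{\tau+o(1)}$ such that
\[
\lim_{t\to\infty}\|n(t)-Q_{\lambda(t),x(t)}\|_{L^1}=0.
\]
\end{itemize}
\end{theorem}

We do not identify the factor $t^{o(1)}$ in (ii), and we do not prove convergence to a self-similar solution in (i).

Section \ref{s2} recalls some known inequalities. Section \ref{s3} contains estimates of the PKS free energy for a single density. In Section \ref{s4} we introduce the modified free energy and bound it uniformly in time, which also gives a short proof of global existence. Section \ref{s5} analyzes concentrated solutions and proves Theorem \ref{main}.

\section{Preliminaries}\label{s2}
Integrals are over $\R^2$ unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm. We write $f\lesssim g$ if $f\le Cg$. Constants may depend on $\tau$ and on the bound $A$ introduced below, and from Section \ref{s4} on also on the initial data. They never depend on time.

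For a bubble $Q=Q_{\e,a}$ we write $r=|y-a|$. Then $\int Q=8\pi$, $-\Delta\ln Q=Q$, and
\[
Q\le\min\{8\e^{-2},2r^{-2}\},\qquad|\nabla\ln Q|^2\le\frac{16}{\e^2+r^2},\qquad\int_{r>\rho}Q\le\frac{8\pi\e^2}{\rho^2}.
\]
Also $\int Qr^p\lesssim\e^p$ for $p\in\{1,\frac32\}$, and $\int_{r<\rho}Qr^2$ is comparable to $\e^2\ln(\rho/\e)$ for $\rho\ge2\e$.

Let $Y:\R^2\to\mathbb S^2$ be the inverse stereographic projection of $(y-a)/\e$. It carries $Q\,dy/8\pi$ to the normalized surface measure and preserves the Dirichlet integral. The lowest eigenvalues of $-Q^{-1}\Delta$ are $0$, $1$ and $3$, and the eigenspace of $1$ is spanned by the components of $Y$. We set
\[
\Lambda(\phi):=8\pi\ln\int\frac{Q}{8\pi}e^\phi.
\]

\begin{lemma}[\cite{Mo,GM}]\label{sphere}
Let $\nabla\phi\in L^2$ and $\int Q\phi=0$. Then $\int Q\exp(4\pi\phi^2/\|\nabla\phi\|^2)\le C$. If in addition $\int Qe^\phi Y=0$, then $\Lambda(\phi)\le\frac14\|\nabla\phi\|^2$.
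\end{lemma}

\begin{lemma}[\cite{He,ChL}]\label{class}
Let $0<P\in L^1(\R^2)$. There is a bubble for which $\int PY=0$. If $\ln P$ is locally bounded and $-\Delta\ln P=P$, then $P$ is itself a bubble.
\end{lemma}

\begin{lemma}[\cite{Ar}]\label{aronson}
If $|{\bf B}|\le B$ on $\R^2\times[0,d]$, then the fundamental solution of $\partial_tn=\nabla\cdot(\nabla n-n{\bf B})$ from $(x',0)$ to $(x,d)$ is at least $C^{-1}e^{-C|x-x'|^2}$, where $C$ depends only on $B$ and $d$.
\end{lemma}

We also need a Hardy-Poincar\'e inequality of the type studied in \cite{BBDGV}.

\begin{lemma}\label{hardy}
Let $\int Qg^2<\infty$, and let $g_0$ be the mean of $g$ on $\{r<\e\}$. Then
\[
\int\frac{(g-g_0)^2}{\e^2+r^2}\,Q\lesssim\int|\nabla g|^2Q.
\]
\end{lemma}
\begin{proof}
Take $\e=1$ and $a=0$, and put $\omega=Q/(1+r^2)$. Then $\nabla\cdot(\omega y)\le-\omega+3\omega{\bf1}_{\{r<1\}}$. Multiply by $(g-g_0)^2$ and integrate by parts. The claim follows from $\omega r^2\le Q$ and the Poincar\'e inequality on the unit disc.
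\end{proof}

Finally, for densities $N,P$ of mass $8\pi$, let $H(N|P)=\int(N\ln\frac NP-N+P)$. The integrand is at least $(\sqrt N-\sqrt P)^2$, so $\|N-P\|_{L^1}^2\lesssim H(N|P)$. We shall use the elementary inequalities
\begin{equation}\label{young}
N\phi\le N\ln\frac NP-N+Pe^\phi,\qquad\int N\phi\le H(N|P)+8\pi\ln\int\frac P{8\pi}e^\phi.
\end{equation}

\section{Estimates of the Free Energy}\label{s3}
In this section $N$ is a smooth, positive and bounded function of mass $8\pi$, with $\nabla\sqrt N\in L^2$ and finite second moment. We put
\[
U=-\frac1{2\pi}\ln|\cdot|*N,\qquad\xi=\nabla(\ln N-U),\qquad D=\int N|\xi|^2,\qquad I=\int N|y|^2.
\]
The functional $\mathcal F[N]=\int(N\ln N-\frac12NU)$ is invariant under translations and mass-preserving dilations. The logarithmic HLS inequality \cite{Be,CL} states that the deficit
\[
\delta:=\mathcal F[N]-\mathcal F[Q_{1,0}]
\]
is nonnegative.

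Since $U+4\ln(1+|y|)$ is bounded, we may define $P=8\pi e^U/\int e^U$. By Lemma \ref{class} we fix a bubble $Q=Q_{\e,a}$ with $\int PY=0$, and call it the \emph{associated bubble}. Let $\varphi=U-\ln Q+\text{const}$, normalized by $\int Q\varphi=0$. Then $\varphi$ is bounded, and
\[
-\Delta\varphi=N-Q,\qquad\|\nabla\varphi\|^2=\int N\varphi,\qquad P=Qe^{\varphi-\Lambda(\varphi)/8\pi}.
\]
The first part of the next lemma follows Carlen's duality argument \cite{Ca}.

\begin{lemma}\label{stab}
We have $\|\nabla\varphi\|^2\le4\delta$, $H(N|Q)\le3\delta$, $\|\varphi\|_{L^\infty}\lesssim\sqrt\delta+\delta$, and
\begin{equation}\label{tail}
\int_{N>KQ}N\le\frac{6\delta}{\ln K}\qquad\text{for }K\ge e^2.
\end{equation}
Moreover, if $\delta\le A$, then $\delta\lesssim H(N|P)$.
\end{lemma}
\begin{proof}
Expanding $\mathcal F$ around $Q$ gives
\begin{equation}\label{dual}
\delta=H(N|Q)-\tfrac12\|\nabla\varphi\|^2=H(N|P)+\tfrac12\|\nabla\varphi\|^2-\Lambda(\varphi).
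\end{equation}
The first two bounds now follow from Lemma \ref{sphere}. On $\{N>KQ\}$ the integrand of $H(N|Q)$ is at least $\frac12N\ln K$, which gives \eqref{tail}.

Next, $\varphi(y)=\int N\Gamma_y$, where the Green function $\Gamma_y$ of the sphere satisfies $\int Q\Gamma_y=0$ and $\int Qe^{|\Gamma_y|}\le C$. Taking $\phi=\pm\sigma\Gamma_y$ in \eqref{young}, we get $|\varphi|\le3\delta/\sigma+C\sigma$ for $0<\sigma\le\frac12$. This proves the $L^\infty$ bound.

For the last assertion, suppose first that $\delta\le\delta_0$ with $\delta_0$ small. Since $\int Qe^\varphi Y=0$, we have $|\int Q\varphi Y|\lesssim\int Q\varphi^2\lesssim\sqrt{\delta_0}\|\nabla\varphi\|$. The list of eigenvalues then gives $\int Q\varphi^2\le(\frac13+C\delta_0)\|\nabla\varphi\|^2$, and so
\[
\Lambda(2\varphi)\le\int Q(e^{2\varphi}-1-2\varphi)\le\tfrac34\|\nabla\varphi\|^2.
\]
By \eqref{young}, $\|\nabla\varphi\|^2\le H(N|P)+\Lambda(2\varphi)-\Lambda(\varphi)$. As $\Lambda(\varphi)\ge0$, we find $\|\nabla\varphi\|^2\le4H(N|P)$ and $\delta\le3H(N|P)$.

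It remains to exclude a sequence $N_j$ with deficits in $[\delta_0,A]$ and $H(N_j|P_j)\to0$. We may assume $Q=Q_{1,0}$. The functions $\varphi_j$ are bounded in $H^1\cap L^\infty(\mathbb S^2)$, so a subsequence converges weakly and a.e.\ to some $\varphi$. Then $P_j$ and $N_j$ converge in $L^1$ to $P=Qe^{\varphi-\Lambda(\varphi)/8\pi}$, and $-\Delta\ln P=P$. Hence $P$ is a bubble, that is, $P/Q=(1-|v|^2)(1-v\cdot Y)^{-2}$ for some $v\in\R^3$ with $|v|<1$. The condition $\int PY=0$ forces $v=0$, so $\varphi=0$. Thus $\|\nabla\varphi_j\|^2=\int N_j\varphi_j\to0$, and the deficits tend to zero by \eqref{dual}. This is a contradiction.
\end{proof}

Next we localize the virial identity, using the symmetrization of \cite{SS}.

\begin{lemma}\label{virial}
For any $a\in\R^2$ and $\rho>0$, let $r=|y-a|$, $\psi_\rho=\rho^2\ln(1+r^2/\rho^2)$ and $z_\rho=r^2/(\rho^2+r^2)$. Then
\begin{equation}\label{vir}
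\int_{r>\rho}N\le4\int Nz_\rho^2\le-\int N\xi\cdot\nabla\psi_\rho+\frac1\pi\Big(\int N\sqrt{z_\rho}\Big)^2.
\end{equation}
\end{lemma}
\begin{proof}
The first inequality is clear. For the second, take $a=0$ and $\rho=1$, and drop the subscripts. Put $p=(1+|y|^2)^{-1}=1-z$ and $p'=(1+|y'|^2)^{-1}$. Then $\Delta\psi=4p^2$, and
\[
k(y,y'):=\frac{(\nabla\psi(y)-\nabla\psi(y'))\cdot(y-y')}{|y-y'|^2}=p+p'-pp'\frac{(|y|^2-|y'|^2)^2}{|y-y'|^2}\le2pp'(1+|y||y'|),
\]
where we used $|y-y'|\le|y|+|y'|$. Therefore
\[
-\int N\xi\cdot\nabla\psi=\int N\Delta\psi-\frac1{4\pi}\iint N(y)N(y')k\ge4\int Np^2-\frac1{2\pi}\Big(\int Np\Big)^2-\frac1{2\pi}\Big(\int Np|y|\Big)^2.
\]
Because $\int N=8\pi$, the first two terms on the right equal $4\int Nz^2-\frac1{2\pi}(\int Nz)^2$. Both $z$ and $p|y|$ are at most $\sqrt z$, and the lemma follows.
\end{proof}

The following rough bound requires no a priori control of $\delta$.

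\begin{lemma}\label{rough}
There is an absolute constant $C$ such that $\delta\le C+C(ID)^{1/4}$.
\end{lemma}
\begin{proof}
By dilation we assume $\|N\|=1$, so that $\int N\ln N\le1$. Let $K$ be a large absolute constant. If $D\ge1/K$, Jensen's inequality gives $\delta\le C+8\pi\ln I$, which suffices.

Suppose $D<1/K$. We claim that, for $K$ large, there is a point $a$ such that
\[
\mu(\rho):=\int N\min\{|y-a|/\rho,1\}\quad\text{satisfies}\quad\mu(K)\le1.
\]
Indeed, let $\|N_j\|=1$ and $D_j\to0$. From $\int|\nabla N|^2/N=\|N\|^2+\int\nabla N\cdot\xi$ we see that $\sqrt{N_j}$ is bounded in $H^1$. By the vanishing lemma of Lions \cite{Li}, translates of a subsequence have a weak limit $\sqrt{N_\infty}\ne0$. Then $N_j\to N_\infty$ in $L^p_{loc}$ for all $p<\infty$, and $\nabla U_j$ converges locally uniformly. In the limit $\nabla N_\infty=N_\infty\nabla U_\infty$ and $-\Delta U_\infty=N_\infty$. By Lemma \ref{class}, $N_\infty$ is a bubble. In particular no mass is lost, so the convergence holds in $L^1$. The claim follows by contradiction.

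The function $\mu$ is nonincreasing, $(\rho\mu)'=\int_{r>\rho}N$, and $|\nabla\psi_\rho|\le\rho$. Hence \eqref{vir} gives $\rho\mu'\le-\frac12\mu+\rho\sqrt{8\pi D}$ for $\rho\ge K$. We also have $I\gtrsim1$ and $|a|\lesssim\sqrt I$, so $\mu(\rho)\lesssim\sqrt I/\rho$. Using the first estimate for $\rho<\rho_1$ and the second for $\rho>\rho_1$, we obtain
\[
\int N\ln^+\frac rK\le\int_K^\infty\mu\,\frac{d\rho}\rho\lesssim1+\rho_1\sqrt D+\frac{\sqrt I}{\rho_1}.
\]
We optimize in $\rho_1$ and conclude with $\ln|y-y'|\le\ln(2K)+\ln^+\frac{|y-a|}K+\ln^+\frac{|y'-a|}K$.
\end{proof}

From now on we fix
\[
R^2=\frac2\tau,\qquad\psi=R^2\ln\Big(1+\frac{|y|^2}{R^2}\Big),\qquad z=\frac{|y|^2}{R^2+|y|^2},\qquad J=\int N\psi,\qquad J_b=R^2\int Nz.
\]
We have $|\nabla\psi|^2\le4\psi$ and $\psi^2\le R^2z|y|^2$. Together with the Cauchy-Schwarz inequality, the definitions give
\begin{equation}\label{moments}
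J_b\le J\le I,\qquad J^2\le J_bI,\qquad\Big(\int N|y|\Big)^2\lesssim J(1+I).
\end{equation}
The main result of this section is the following.

\begin{proposition}\label{loj}
Assume $\int Ny=0$ and $\delta+I\le A$, and let $Q_{\e,a}$ be the associated bubble.
\begin{itemize}
\item[(i)] For each $j>0$ there is $\e_j>0$ such that $J\ge j$ implies $\e\ge\e_j$.
\item[(ii)] There is $j_1>0$ such that, if $J\le j_1$ and $L:=\ln(1/J)$, then
\begin{equation}\label{lojineq}
\e^2+|a|^2\lesssim J,\qquad\delta\lesssim L^{-1/8}D+L^{1/4}J.
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
(i) Suppose $\e\to0$ along a sequence of densities. By \eqref{tail} with $K=\e^{-1/2}$, the mass of $N$ outside $\{r<\sqrt\e\}$ tends to zero. Since $I\le A$ and $\int Ny=0$, we get $a\to0$, and then $J\to0$.

(ii) For small $J$, the disc $\{|y|^2<J\}$ carries at least half of the mass of $N$. By \eqref{tail} with $K$ large, it carries a fixed fraction of the mass of $Q$. The pointwise bounds on $Q$ then give $\e^2+|a|^2\lesssim J$.

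By Lemma \ref{stab}, $P$ and $Q$ are comparable and it is enough to estimate $H(N|P)$. Put $g=\sqrt{N/P}$, so that $\int P|\nabla g|^2=D/4$. Let $g_0$ be as in Lemma \ref{hardy}, and note that $0\le g_0\lesssim1$. Define
\[
w=(g-g_0)\sqrt Q,\qquad\Sigma=J+D,\qquad B=\Sigma/\e^2.
\]
Then
\begin{equation}\label{w}
\int\frac{w^2}{\e^2+r^2}+\|\nabla w\|^2\lesssim\Sigma,\qquad N\lesssim Q+w^2,\qquad w^2\lesssim N+Q.
\end{equation}
In particular $\|w\|\lesssim1$, and for $\rho\ge\e$,
\begin{equation}\label{wsplit}
\|w\|^2\lesssim\rho^2\Sigma+\frac{\e^2}{\rho^2}+\int_{r>\rho}N.
\end{equation}

\noindent{\bf Step 1}: We show that
\begin{equation}\label{Hw}
H(N|P)\lesssim J+\|w\|^2\ln(e+B).
\end{equation}
The integrand of $H(N|P)$ is $P(g^2\ln g^2-g^2+1)$. Since $\int Pg^2=\int P$, we have $|g_0-1|\lesssim\|w\|$ and $\int P(g-1)^2\lesssim\|w\|^2$. This controls the integral outside $O=\{g>2g_0+2\}$. On $O$ we have $w^2\lesssim N$, and the integrand is at most a constant times
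\[
w^2\ln\frac{w^2}Q\le w^2\Big(\frac{w^2}\Sigma+\ln B+2\ln^+(\e^2+r^2)\Big).
\]
Ladyzhenskaya's inequality gives $\int w^4\lesssim\Sigma\|w\|^2$. Also $\ln^+(\e^2+r^2)\lesssim\psi$, because $\e+|a|$ is small. This proves \eqref{Hw}.

\smallskip
\noindent{\bf Step 2}: Suppose $B\le L^2$. Choose $\rho^4=J/\Sigma\le1$. If $\rho\ge\e$, then \eqref{wsplit} and $\int_{r>\rho}N\lesssim J/\rho^2$ give $\|w\|^2\lesssim\sqrt{J\Sigma}$. If $\rho<\e$, the same bound holds because $\sqrt{J\Sigma}=J/\rho^2\gtrsim1$. Hence
\[
H(N|P)\lesssim\sqrt{J\Sigma}\,\ln L\lesssim L^{-1/8}\Sigma+L^{1/4}J.
\]

\noindent{\bf Step 3}: Suppose $B>L^2$. Put $\sigma=\e\sqrt\Sigma=\Sigma/\sqrt B$. We claim that
\begin{equation}\label{wsigma}
\|w\|^2\lesssim\sigma\sqrt{\ln(e+1/\sigma)}.
\end{equation}
We may assume that $\sigma$ is small. With $\rho=\e/\sqrt\sigma$, estimate \eqref{wsplit} reads $\|w\|^2\lesssim\sigma+\int_{r>\rho}N$. By \eqref{tail} with $K=\sigma^{-1/2}$, the right side is small. Moreover, \eqref{w} gives
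\[
D\int N|\nabla\psi_\rho|^2\lesssim\sigma^2\ln\frac1\sigma+\sigma\|w\|^2,\qquad\int N\sqrt{z_\rho}\lesssim\sqrt\sigma+\|w\|^2.
\]
Inserting these bounds in \eqref{vir}, we find
\[
\|w\|^2\lesssim\sigma\sqrt{\ln(1/\sigma)}+\sqrt\sigma\,\|w\|+\|w\|^4.
\]
Since $\|w\|$ is small, \eqref{wsigma} follows. Finally $1/\sigma\le\sqrt B/J$, so that
\[
\|w\|^2\lesssim\Sigma B^{-1/2}\sqrt{L+\ln B}\lesssim\Sigma B^{-1/4}.
\]
By \eqref{Hw}, $H(N|P)\lesssim J+L^{-1/8}\Sigma$. This completes the proof.
\end{proof}

\section{Global-in-time Existence}\label{s4}
Let $(n,c)$ be the maximal solution with data as in Theorem \ref{main}. By \eqref{scaling} we may assume $T_*>1$. Given a $C^1$ path $b(t)$ in $\R^2$, we use the variables
\[
y=\frac{x-b(t)}{\sqrt t},\qquad s=\ln t,\qquad N(y,s)=tn(x,t),\qquad V(y,s)=c(x,t),\qquad\beta=\sqrt t\,b'(t),
\]
for $0\le s<s_*:=\ln T_*$. The system becomes
\begin{equation}\label{ss}
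N_s=\nabla\cdot\Big(\nabla N-N\big(\nabla V-\tfrac y2-\beta\big)\Big),\qquad V_s=\frac1\tau(\Delta V+N)+\big(\tfrac y2+\beta\big)\cdot\nabla V.
\end{equation}
The notation of Section \ref{s3} now refers to $N(\cdot,s)$. Define
\[
\theta=\frac4{|y|^2}\big(1-e^{-\tau|y|^2/4}\big),\qquad G=\nabla\cdot(\theta y)=2\tau e^{-\tau|y|^2/4},\qquad\bE=-\frac{4y}{|y|^2}+\theta y.
\]
Thus $\bE$ is the field of a point mass. Note that
\begin{equation}\label{theta}
\tau(1-z)\le\theta\le\tau,\qquad\theta|y|^2\lesssim z.
\end{equation}
The role of the fluid velocity is played by the gradient field
\[
\bu:=\nabla V-\nabla U-\theta y.
\]
With $\hat f(k)=\int e^{-ik\cdot y}f\,dy$, we have $\hat G=8\pi e^{-|k|^2/\tau}$ and
\begin{equation}\label{uhat}
\nabla\cdot\bu=\Delta V+N-G,\qquad\hat\bu=ik\Big(\hat V-\frac{\hat N-\hat G}{|k|^2}\Big).
\end{equation}
Since $N$ and $G$ have the same mass, $\bu\in H^1$. We introduce the following modification of \eqref{free} and its dissipation:
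\begin{equation}\label{modified}
\cE=\delta+\frac12\|\bu\|^2,\qquad\cD=\int N|\zeta|^2+\frac1\tau\|\nabla\bu\|^2,\qquad\text{where }\zeta=\bu-\xi.
\end{equation}

\begin{lemma}\label{energy}
For $\phi\in\{y_1,y_2,|y|^2,\psi\}$ we have
\begin{align}
\cE_s&=-\cD-\int N\theta\,y\cdot\zeta+\beta\cdot\int G\bu,\label{dE}\\
\frac d{ds}\int N\phi&=\int N\nabla\phi\cdot\big(\zeta+(\theta-\tfrac12)y-\beta\big).\label{dphi}
\end{align}
Moreover, with $\bar\bu=\frac1{8\pi}\int Q\bu$,
\begin{equation}\label{DD}
D+|\bar\bu|^2\lesssim(1+\delta)\cD.
\end{equation}
\end{lemma}
\begin{proof}
We have $\nabla N-N\nabla V=-N(\zeta+\theta y)$, and \eqref{dphi} follows from \eqref{ss}. Both terms of $\cE$ are invariant under translations and dilations, so we may differentiate them in the original variables. For the first one this gives $\delta_s=\int N(\zeta+\theta y)\cdot\xi$.

Put $\tilde\bu(x,t)=t^{-1/2}\bu(y,s)$, $\tilde G(x,t)=t^{-1}G(y)$ and $f=\Delta c+n$. Then $f_t=\tau^{-1}\Delta f+n_t$ and $\tilde G_t=\tau^{-1}\Delta\tilde G-b'\cdot\nabla\tilde G$. Since $\tilde\bu=\nabla\Delta^{-1}(f-\tilde G)$, we obtain
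\[
\partial_t\tilde\bu=\frac1\tau\Delta\tilde\bu+\nabla\Delta^{-1}\nabla\cdot\big(\nabla n-n\nabla c+b'\tilde G\big).
\]
Testing with $\tilde\bu$ yields
\[
\frac12\frac d{ds}\|\bu\|^2=-\frac1\tau\|\nabla\bu\|^2-\int N(\zeta+\theta y)\cdot\bu+\beta\cdot\int G\bu.
\]
The sum of the two identities is \eqref{dE}.

By Lemma \ref{sphere},
\begin{equation}\label{moser}
\int Q\exp\big(|\bu-\bar\bu|^2/\|\nabla\bu\|^2\big)\le C.
\end{equation}
Hence $\int N|\bu-\bar\bu|^2\lesssim(1+\delta)\|\nabla\bu\|^2$, by \eqref{young} and Lemma \ref{stab}. By antisymmetry $\int N\xi=0$, so $\int N\bu=\int N\zeta$. It follows that $|\bar\bu|^2+\int N|\bu|^2\lesssim(1+\delta)\cD$. Since $\xi=\bu-\zeta$, this proves \eqref{DD}.
\end{proof}

\begin{proposition}\label{apriori}
Let $b(t)=\frac1{8\pi}\int xn\,dx$ be the center of mass. There is $A>0$ such that, for $0\le s<s_*$,
\begin{equation}\label{A}
\cE(s)+I(s)+e^{-s}|b(e^s)|^2+\int_s^{\min\{s+1,s_*\}}\cD\le A.
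\end{equation}
If $\tau\le1/2$ and $s_*=\infty$, then $I(s)\to0$.
\end{proposition}
\begin{proof}
We first work with $b\equiv0$. By Lemma \ref{energy} and Young's inequality,
\begin{equation}\label{lyap}
\Big(\cE+\frac I4\Big)_s=-\cD+\int N\big(\tfrac12-\theta\big)\big(y\cdot\zeta-\tfrac12|y|^2\big)\le-\frac12\cD-\frac18\int N(1-4\theta^2)|y|^2.
\end{equation}
Since $\theta|y|$ is bounded, the right side is at most $C-\frac18(\cD+I)$. It is therefore negative unless $\cD+I\lesssim1$.

At a time when $\cD+I\lesssim1$, Lemma \ref{rough} and \eqref{DD} give $\delta\lesssim(1+\delta)^{1/4}$, so $\delta\lesssim1$. Also $\|V\|_{L^1}\lesssim1$ by \eqref{mildc}, so \eqref{uhat} gives $|\hat\bu|\lesssim1$ for $|k|\le1$. Thus $\|\bu\|^2\lesssim1+\|\nabla\bu\|^2\lesssim1$. We have shown that $\cE+I/4$ decreases whenever it exceeds a fixed constant, so it is bounded. Integrating \eqref{lyap} then bounds the integral of $\cD$ over unit intervals.

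If $\tau\le1/2$, then $1-4\theta^2\gtrsim\min\{|y|^2,1\}$. By the Cauchy-Schwarz inequality, the last integral in \eqref{lyap} dominates $I^2$. Hence $\cD+I^2\in L^1(0,s_*)$. By \eqref{dphi}, $|(I^2)_s|\lesssim\cD+I^2$, and so $I\to0$ if $s_*=\infty$.

The bound on $I$ shows that the center of mass is $O(\sqrt t)$. Moving the origin there decreases $I$. Up to translation, it changes $\bu$ by the difference between $\theta y$ and a bounded translate of it, which is bounded in $H^1\cap L^\infty$. This proves the proposition.
\end{proof}

From now on $b$ is the center of mass. Then $\int Ny=0$ and Proposition \ref{loj} applies. By \eqref{dphi} and \eqref{theta},
\begin{equation}\label{beta}
|\beta|^2\lesssim J+\cD,\qquad|J_s|\lesssim\sqrt{J(J+\cD)}.
\end{equation}
Let $\lambda(t)=\sqrt t\,\e(\ln t)$ be the width of the associated bubble in the original variables. We next show that it controls the solution.

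\begin{lemma}\label{reg}
Let $t\ge4\rho^2$ and $[t-3\rho^2,t]\subset[1,T_*)$. If $\lambda\ge\rho$ on this interval, then
\[
\rho^2\|n(t)\|_{L^\infty}+\rho\|\nabla c(t)\|_{L^\infty}\lesssim1.
\]
\end{lemma}
\begin{proof}
We use \eqref{scaling} to make $\rho=1$, which does not change $\|\nabla c_0\|$. Let $f=\Delta c+n$. On $[t-3,t]$, by \eqref{tail}, \eqref{uhat} and \eqref{A},
\[
\int_{n>8K}n\le\frac{6A}{\ln K},\qquad\int_{t-3}^t\|f\|^2\lesssim1.
\]
For $v=n^{3/2}$ and $m=\|v\|^2$ we have
\[
m'+\frac83\|\nabla v\|^2=2\int n^3(n-f)\le2\int n^4+C\|f\|\|v\|\|\nabla v\|.
\]
The Sobolev inequality $\|\phi^2\|\lesssim\|\nabla\phi^2\|_{L^1}$, applied to $\phi=(n-8K)_+$, gives $\int\phi^4\lesssim\|\phi\|_{L^1}\|\nabla v\|^2$. Choosing $K$ large, we get $8\int n^4\le\|\nabla v\|^2+C$. By H\"older's inequality $m^{3/2}\le6\int n^4$. Therefore
\[
m'+m^{3/2}\le C\|f\|^2m+C,
\]
and $m\lesssim1$ on $[t-2,t]$, whatever the value of $m(t-3)$.

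Recall that $\|\nabla e^{\sigma\Delta}\phi\|_{L^\infty}\lesssim\sigma^{-1/2-1/p}\|\phi\|_{L^p}$. We apply this in \eqref{mildc}, with $p=3$ on the last unit of time and $p=1$ before. This gives $\|\nabla c\|_{L^\infty}\lesssim1$ on $[t-1,t]$. The formula \eqref{mildn}, started at $t-1$, then bounds $n(t)$.
\end{proof}

We now bound from below the mass which stays away from the center, using the logarithmic functional of Nash \cite{Na}. It is essential that the exponent $\gamma$ be less than $2$.

\begin{lemma}\label{survival}
There are $\gamma\in(1,2)$ and $h\in C_c^\infty(\R^2\setminus\{0\})$ with $\|h\|=1$, both depending only on $\tau$, such that for $0\le s_0\le s<s_*$,
\[
\ln J(s)\ge\int h^2\ln N(s_0)-\gamma(s-s_0)-C\int_{s_0}^s(\cE+J+\cD)-C.
\]
\end{lemma}
\begin{proof}
Let ${\bf B}=\nabla V-\frac y2-\beta$. By \eqref{ss},
\[
\frac d{ds}\int h^2\ln N=\int(h\nabla\ln N-2\nabla h)\cdot(h\nabla\ln N-h{\bf B})\ge-\big\|\nabla h-\tfrac12h{\bf B}\big\|^2.
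\]
Let ${\bf B}_*=\bE-\frac y2$, and let $h_*$ be the multiple of $|y|^2e^{-|y|^2/8}$ with $\|h_*\|=1$. Since $\tau>0$,
\[
\big\|\nabla h_*-\tfrac12h_*{\bf B}_*\big\|^2=\int\frac{4h_*^2}{|y|^2}\big(1+e^{-\tau|y|^2/4}\big)^2<16\int\frac{h_*^2}{|y|^2}=2.
\]
Cutting off $h_*$ near $0$ and $\infty$ and normalizing, we obtain $h$ and $\gamma\in(1,2)$ with $\|\nabla h-\frac12h{\bf B}_*\|^2<\gamma$. Now
\[
{\bf B}-{\bf B}_*=\bu+\nabla\varphi-\beta+\Big(\nabla\ln Q+\frac{4y}{|y|^2}\Big).
\]
On the support of $h$ the last term is $O(\sqrt J)$. This follows from Proposition \ref{loj}(ii) if $J$ is small, and from Proposition \ref{loj}(i) otherwise. With Lemma \ref{stab} and \eqref{beta} we get $\|h({\bf B}-{\bf B}_*)\|^2\lesssim\cE+J+\cD$. Hence
\[
\frac d{ds}\int h^2\ln N\ge-\gamma-C(\cE+J+\cD).
\]
Finally, $\int h^2\ln N\le\ln\int h^2N\le\ln J+C$ by Jensen's inequality.
\end{proof}

\begin{proposition}\label{global}
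$T_*=\infty$.
\end{proposition}
\begin{proof}
Suppose $T_*<\infty$. By Lemma \ref{survival} and \eqref{A}, $J$ has a positive lower bound on $[0,s_*)$. By Proposition \ref{loj}(i), so does $\lambda$. Lemma \ref{reg} then shows that $\|n(t)\|_{L^\infty}$ stays bounded as $t\uparrow T_*$, a contradiction.
\end{proof}

\section{Long-time Behavior}\label{s5}
We now study the solution on an interval $[s_0,s_1)$, with $0\le s_0<s_1\le\infty$, on which it is concentrated:
\begin{equation}\label{conc}
J(s)\le j_0\qquad\text{for }s_0\le s<s_1.
\end{equation}
Unless stated otherwise, constants do not depend on $s_0$, $s_1$ or the small number $j_0$. We fix $\gamma<\gamma_1<\gamma_2<2$.

The first lemma says that the modified free energy relaxes at the rate $\gamma_1$ to a level set by $J$. The proof uses Schonbek's Fourier splitting \cite{Sc}. It also uses that a concentrated mass moves slowly because its field has infinite Dirichlet energy, a mechanism familiar from Ginzburg-Landau vortices \cite{JS}.

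\begin{lemma}\label{relax}
If \eqref{conc} holds with $j_0$ small, there is a locally absolutely continuous function $X\ge\cE+J+I^2$ on $[s_0,s_1)$ such that $X(s_0)\le C$ and
\begin{equation}\label{dX}
X_s\le-\gamma_1X-\cD+CL^{1/4}J,\qquad L=\ln(1/J).
\end{equation}
\end{lemma}
\begin{proof}
{\bf Step 1}: By \eqref{dE}, \eqref{beta}, \eqref{lojineq} and \eqref{DD}, for $j_0$ small,
\[
(\cE+J)_s+2(\cE+J)\le-\tfrac34\cD+CL^{1/4}J+C\|\bu\|^2.
\]
By \eqref{dphi}, $I_s\le-I+CJ+2\sqrt{I\cD}$. Since $I\le A$, this implies $(I^2)_s\le-\gamma_2I^2+C(J+\cD)$. So for a small constant $\sigma_1>0$, the function $X_1=\cE+J+\sigma_1I^2$ satisfies
\begin{equation}\label{dX1}
(X_1)_s+\gamma_2X_1\le-\tfrac12\cD+CL^{1/4}J+C\|\bu\|^2.
\end{equation}

\noindent{\bf Step 2}: We estimate the motion of the center. Let $\eta\in(0,1)$. The field $\bE$ is radial and is not square integrable near $0$. Hence there is a smooth radial function $\Theta$, supported in the unit disc and constant near $0$, such that
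\[
\|\nabla\Theta\|\le\eta,\qquad\int\nabla\Theta\otimes\bE=-\mathrm{Id}.
\]
We have $\nabla V-\bE=\bu+\nabla U+4y/|y|^2$. For $\Phi\in C_c^\infty$, the convolution of $\Phi$ with $y/|y|^2$ is Lipschitz, so \eqref{moments} gives
\begin{equation}\label{test}
\Big|\int\Phi\,(\nabla V-\bE)\Big|\le\|\Phi\|\|\bu\|+C_\Phi\sqrt J.
\end{equation}
Define $q=\int V\nabla\Theta=-\int\Theta\,(\nabla V-\bE)$. Since $\nabla\Theta$ is odd, \eqref{ss} and \eqref{uhat} yield
\[
q_s+\beta=\int\Big(\frac1\tau\nabla\cdot\bu+\big(\tfrac y2+\beta\big)\cdot(\nabla V-\bE)\Big)\nabla\Theta.
\]
We now use \eqref{test}, \eqref{beta}, $\|\Theta\|\lesssim\eta$ and $\|\bu\|\lesssim1$. If $j_0$ is small in terms of $\eta$, we obtain
\begin{equation}\label{omega}
\omega:=\sqrt J+|q|+\big|\beta+q_s+\tfrac12q\big|\le C\eta\big(\sqrt\cD+\|\bu\|\big)+C_\eta\sqrt J,
\end{equation}
where $C$ does not depend on $\eta$. The $s$-derivative of $b(e^s)+e^{s/2}q(s)$ is $e^{s/2}(\beta+q_s+\frac12q)$. Therefore
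\begin{equation}\label{shift}
e^{-s/2}|b(e^s)-b(e^{s'})|\le\omega(s)+\omega(s')+\int_{s'}^s\omega,\qquad s_0\le s'\le s.
\end{equation}

\noindent{\bf Step 3}: We estimate the low frequencies of $\bu$. Fix $t=e^s$, and for $0<\sigma<1$ put $N^\sigma(y)=tn(b(t)+\sqrt t\,y,\sigma t)$. Put also $V^0(y)=c_0(b(t)+\sqrt t\,y)$, so that $|\hat V^0|\lesssim e^{-s}$. By \eqref{mildc} and \eqref{uhat},
\[
\hat\bu=ik\Big(e^{-|k|^2/\tau}\hat V^0+\frac1\tau\int_0^1e^{-(1-\sigma)|k|^2/\tau}(\hat N^\sigma-8\pi)\,d\sigma-\frac{\hat N-8\pi}{|k|^2}\Big).
\]
By \eqref{moments}, $|\hat N-8\pi|\lesssim|k|\sqrt J$. Write $\sigma=e^{s'-s}$. For $s'<s_0$ we use $|\hat N^\sigma-8\pi|\le16\pi$. For $s'\ge s_0$, by \eqref{moments}, $|\hat N^\sigma-8\pi|$ is at most $C|k|$ times the right side of \eqref{shift}. Thus $|\hat\bu|\le C_K(\omega+Z)$ for $|k|\le K$, where
\[
Z(s)=e^{s_0-s}+\int_{s_0}^se^{s'-s}\omega(s')\,ds'.
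\]
By Plancherel's theorem and the identity $Z_s=-Z+\omega$,
\begin{equation}\label{low}
\|\bu\|^2\le\tau K^{-2}\cD+C_K(\omega^2+Z^2),\qquad(Z^2)_s\le-\gamma_2Z^2+C\omega^2.
\end{equation}

\noindent{\bf Step 4}: We insert \eqref{low} in \eqref{dX1}, and fix first $K$ and then $K'$ large. The function $X_2=X_1+K'Z^2$ satisfies
\[
(X_2)_s+\gamma_1X_2\le-\tfrac14\cD-(\gamma_2-\gamma_1)X_1+CL^{1/4}J+C\omega^2,
\]
with $C$ independent of $\eta$. Since $\|\bu\|^2\le2X_1$, by \eqref{omega} we can fix $\eta$ so small that the right side is at most $-\frac18\cD+CL^{1/4}J$. A large multiple of $X_2$ has the required properties.
\end{proof}

Integrating \eqref{dX}, we obtain
\begin{equation}\label{Xsmall}
X(s)\lesssim e^{s_0-s}+\sqrt{j_0},\qquad\int_{s_0}^s(X+\cD)\lesssim1+\sqrt{j_0}\,(s-s_0).
\end{equation}
In particular $X\lesssim\sqrt{j_0}$ for $s\ge\bar s_0:=s_0+\ln(1/j_0)$. For these times we set
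\[
\ell=\ln\frac1X,\qquad W=\frac X{\sqrt\ell},\qquad\cG=\frac{\cD}{\sqrt\ell}.
\]
The next lemma shows that $\bu$ has little effect on the second moment. The reason is that the second moment of a bubble diverges logarithmically, which makes $\e^2$ smaller than $J$ by a factor $\ell$.

\begin{lemma}\label{system}
Let $\kappa\in(0,1)$. If \eqref{conc} holds with $j_0$ small in terms of $\kappa$, then on $[\bar s_0,s_1)$,
\begin{align}
W_s&\le-\gamma_1W-\cG+\kappa(J+W),\label{sW}\\
J_s&\ge(2\tau-1)J_b-\kappa(J+W+\cG),\label{sJ}\\
I_s&\le-I+2\int N\theta|y|^2+\kappa(J+W+\cG).\label{sI}
\end{align}
Moreover, $|a|\lesssim\e+X^{3/4}$.
\end{lemma}
\begin{proof}
We have $\ell^{-1/2}\le dW/dX\le2\ell^{-1/2}$. Since $L=\ell+\ln(X/J)$, concavity gives $L^{1/4}J\le\ell^{1/4}J+\ell^{-3/4}X$. Thus \eqref{dX} implies \eqref{sW} with $C\ell^{-1/4}$ in place of $\kappa$.

Next let $\rho=\e X^{-1/4}$, which is at most $1$ by \eqref{lojineq}. Since $\|\sqrt N-\sqrt Q\|^2\le3X$,
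\[
\e^2\ell\lesssim\int_{r<\rho}Qr^2\le2\int_{r<\rho}Nr^2+6\rho^2X\lesssim J.
\]
Therefore
\begin{equation}\label{mu}
\e+X^{2/3}\lesssim\mu:=\sqrt{(J+W)/\ell}.
\end{equation}

Let $N^\sharp=N{\bf1}_{\{N>e^2Q\}}$. Then $N\le e^2Q+N^\sharp$, and $\int N^\sharp\le3X$ by \eqref{tail}. Recall that $I\le\sqrt X$. From $\int Ny=0$ we get
\[
8\pi|a|\le\int Nr\lesssim\e+\sqrt{XI}+X|a|.
\]
Hence $|a|+\int N|y|\lesssim\e+X^{3/4}\lesssim\mu$.

We claim that
\begin{equation}\label{work}
\int N|y||\bu|\lesssim\mu\sqrt\cD.
\end{equation}
The contribution of $\bar\bu$ is bounded by \eqref{DD}. H\"older's inequality with exponents $\frac32$ and $3$, together with \eqref{moser}, gives $\int Q|y||\bu-\bar\bu|\lesssim(\e+|a|)\|\nabla\bu\|$. For the remaining part, put $\phi=|\bu-\bar\bu|^2/\|\nabla\bu\|^2$. We apply the first inequality in \eqref{young} to $\phi-\ell$, with $Q$ in place of $P$, and integrate over $\{N>e^2Q\}$. This gives $\int N^\sharp\phi\lesssim X\ell$, and so
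\[
\int N^\sharp|y||\bu-\bar\bu|\lesssim(IX\ell)^{1/2}\|\nabla\bu\|\lesssim X^{2/3}\|\nabla\bu\|.
\]
Now \eqref{work} follows from \eqref{mu}.

By \eqref{theta} and $\tau R^2=2$,
\[
(\theta-\tfrac12)\,y\cdot\nabla\psi=(2\theta-1)R^2z\ge(2\tau-1)R^2z-4z^2.
\]
We combine this with \eqref{dphi} and with Lemma \ref{virial}, applied with center $0$ and radius $R$. The terms $4\int Nz^2$ cancel, and we obtain
\[
J_s\ge(2\tau-1)J_b-C\Big(\int N|y|\Big)^2-2\int N|y|\big(|\bu|+|\beta|\big).
\]
Since the mass is critical, $\int Ny\cdot\xi=0$. Thus \eqref{dphi} also gives
\[
I_s=-I+2\int N\theta|y|^2+2\int Ny\cdot\bu.
\]
By \eqref{work} and \eqref{beta}, the error terms in the last two displays are bounded by
\[
C\big(\mu^2+\mu\sqrt{J+\cD}\big)\lesssim\ell^{-1/4}(J+W+\cG).
\]
As $\ell\ge\frac12\ln(1/j_0)-C$, the lemma follows.
\end{proof}

In what follows $\kappa$ is so small that
\[
4\kappa<\gamma_1-\gamma,\qquad3\kappa\le\min\{\tau,\tfrac12\}.
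\]
Then $\nu:=\max\{1-2\tau,0\}+3\kappa$ satisfies $\nu\le1-\min\{\tau,\frac12\}$. Since $\gamma_1-2\kappa>1$ and $0\le J_b\le J$, Lemma \ref{system} implies, for $i=1,2$,
\begin{align}
(J-iW)_s&\ge(2\tau-1)J_b-3\kappa J+iW\ge-\nu(J-iW),\label{lower}\\
(I+W)_s&\le-(I+W)+2\int N\theta|y|^2+2\kappa J.\label{upper}
\end{align}
The first inequality is useful only once $J$ dominates $W$. Lemma \ref{survival} forces this to happen after a bounded time.

\begin{proposition}\label{cone}
Assume \eqref{conc} with $j_0$ small in terms of $\kappa$, and suppose that $N(s_0)\ge m>0$ on the support of $h$. There are $S>0$ and $j_*>0$, depending on $\kappa$, $j_0$ and $m$ but not on $s_0$ or $s_1$, such that $s_0+S\ge\bar s_0$ and, for $s\in[s_0,s_1)$,
\[
J\ge j_*\quad\text{if }s\le s_0+S,\qquad2W\le J\ \text{ and }\ I\le C_1J\quad\text{if }s\ge s_0+S.
\]
The constant $C_1$ depends only on $\tau$.
\end{proposition}
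\begin{proof}
In this proof $C'$ denotes constants that may depend on $\kappa$, $j_0$ and $m$. By Lemma \ref{survival} and \eqref{Xsmall}, for $j_0$ small,
\begin{equation}\label{Jlow}
J(s)\ge\frac1{C'}e^{-(\gamma+\kappa)(s-s_0)}.
\end{equation}
This gives the first assertion for any fixed $S$.

If $J\le2W$ on $[\bar s_0,s]$, then \eqref{sW} gives $J(s)\le2W(s)\le C'e^{-(\gamma_1-3\kappa)(s-s_0)}$. Since $\gamma_1-3\kappa>\gamma+\kappa$, comparison with \eqref{Jlow} shows that $s-s_0\le C'$. So either $s_1-s_0\le C'$, and there is nothing more to prove, or $J>2W$ at some time $s_2\in[\bar s_0,s_0+C']$.

In the latter case, \eqref{lower} with $i=2$ gives $J\ge2W$ on $[s_2,s_1)$. Then \eqref{lower} with $i=1$ gives
\begin{equation}\label{growth}
J(s)\ge\tfrac12e^{-\nu(s-s')}J(s'),\qquad s_2\le s'\le s<s_1.
\end{equation}
By \eqref{upper}, \eqref{theta} and \eqref{growth},
\[
I(s)\le Ce^{s_2-s}+C_\tau\int_{s_2}^se^{s'-s}J(s')\,ds'\le Ce^{s_2-s}+\frac{2C_\tau}{1-\nu}J(s),
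\]
where $C_\tau$ depends only on $\tau$. By \eqref{Jlow} and \eqref{growth}, $Ce^{s_2-s}\le J(s)$ once $s-s_0\ge C'$. This completes the proof.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
The solution is global by Proposition \ref{global}. At least half of its mass lies in the disc $\{|x-b|^2\le tI/4\pi\}$, so
\begin{equation}\label{below}
t\|n(t)\|_{L^\infty}\gtrsim\frac1{I(\ln t)}.
\end{equation}

\noindent{\bf Case $\tau>1/2$.} The lower bound in (i) follows from \eqref{below} and \eqref{A}. For the upper bound, by Proposition \ref{loj}(i) and Lemma \ref{reg}, it suffices to show that $\inf_{s\ge0}J>0$.

Fix $\kappa$ as above with $3\kappa\le(2\tau-1)/C_1$. Then fix $j_0$ as in Proposition \ref{cone}, with $j_0<\min_{[0,1]}J$. Let $(s_0,s_1)$ be a connected component of $\{J<j_0\}$, so that $s_0>1$ and $J(s_0)=j_0$. By \eqref{beta} and \eqref{A}, $J$ is uniformly continuous. Hence $J\ge j_0/2$ on $[s_0-d,s_0]$, for some $d\in(0,1)$ independent of $s_0$. By Proposition \ref{loj}(i) and Lemma \ref{reg}, $\sqrt t\,\|\nabla c(t)\|_{L^\infty}$ is bounded for $\ln t\in[s_0-d/2,s_0]$, uniformly in $s_0$. By \eqref{A}, half of the mass lies in $\{|x|\le C\sqrt t\}$. After the scaling \eqref{scaling} with $\rho=e^{s_0/2}$, Lemma \ref{aronson} gives $N(s_0)\ge m$ on the support of $h$, with $m>0$ independent of $s_0$.

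Proposition \ref{cone} now yields $J\ge j_*$ up to time $\min\{s_0+S,s_1\}$. On $[s_0+S,s_1)$ we have $J_b\ge J/C_1$ by \eqref{moments}. The first inequality in \eqref{lower} then shows that $J-W$ is nondecreasing there, so $J\ge j_*/2$. Since $j_*$ is the same for all components, (i) is proved.

\smallskip
\noindent{\bf Case $\tau\le1/2$.} By Proposition \ref{apriori}, $J\le I\to0$. In particular $t\|n(t)\|_{L^\infty}\to\infty$, by \eqref{below}. For each small $\kappa$, Proposition \ref{cone} applies on some interval $[s_0,\infty)$. From \eqref{growth}, and from \eqref{upper} with $\theta\le\tau$, we get for large $s$
\[
C_\kappa^{-1}e^{(2\tau-1-3\kappa)s}\le J(s)\le I(s)\le C_\kappa e^{(2\tau-1+2\kappa)s}.
\]
As $\kappa$ is arbitrary,
\begin{equation}\label{IJ}
J=t^{2\tau-1+o(1)},\qquad I=t^{2\tau-1+o(1)}.
\end{equation}

It remains to pass from $J$ to $\e$. Fix one admissible $\kappa$. For large $s$, Proposition \ref{cone} and \eqref{moments} give $J\le C_1J_b$ and
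\[
\delta\le X=W\sqrt\ell\le J\sqrt L.
\]
We apply \eqref{tail} with $K=\exp(L^{3/4})$, and use the bound on $|a|$ in Lemma \ref{system}. This gives
\[
J\lesssim J_b\lesssim K\int Qz+\frac\delta{\ln K}\lesssim K\Big(\e^2\ln\frac1\e+X^{3/2}\Big)+L^{-1/4}J.
\]
Here $K=J^{-o(1)}$ and $KX^{3/2}=o(J)$. Thus $\e^2\ln(1/\e)\ge J^{1+o(1)}$. Since also $\e^2\lesssim J$, we conclude that $\e^2=J^{1+o(1)}$. By \eqref{IJ}, $\lambda(t)=t^{\tau+o(1)}$.

Lemma \ref{reg}, with $\rho=\min\{\sqrt t/3,\inf_{[t/2,t]}\lambda\}$, now gives $\|n(t)\|_{L^\infty}\le t^{-2\tau+o(1)}$. The reverse inequality follows from \eqref{below} and \eqref{IJ}. Finally, with $x(t)=b(t)+\sqrt t\,a$, Lemma \ref{stab} gives
\[
\|n(t)-Q_{\lambda(t),x(t)}\|_{L^1}^2\lesssim\delta\le J\sqrt L\to0.
\]
This proves (ii). In both cases we have obtained \eqref{rate}, and with it the boundedness of $n$.
\end{proof}

\end{document}
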